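\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Poisson-Dirichlet cycles at all supercritical times]
{Poisson-Dirichlet cycles and split-merge dynamics for the interchange process at all supercritical times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interchange process on a large torus of dimension $d\ge3$, at any time $\beta$ for which the infinite cycles of the process on $\Z^d$ have density $\rho(\beta)>0$. We prove that the macroscopic cycles cover a fraction $\rho(\beta)$ of the torus and that their normalized lengths converge to the Poisson-Dirichlet law. This was conjectured by Goldschmidt, Ueltschi and Windridge and by Ioffe and T\'oth, and was known for large $\beta$ only. We also prove that these lengths evolve according to the split-merge chain, and we identify its rate.
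\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $\Omega_1$ be the set of nonincreasing sequences of nonnegative numbers with sum one. The \emph{split-merge chain} on $\Omega_1$ moves by choosing two parts independently, with probabilities equal to their sizes. Two different parts are replaced by their sum, and a part chosen twice is cut at a uniform point. The Poisson-Dirichlet law $PD(1)$ is the limit law of the normalized cycle lengths of a uniform permutation \cite{ABT}. Tsilevich \cite{Ts} found that it is invariant for the chain. Mayer-Wolf, Zeitouni and Zerner \cite{MZZ} proved that it is reversing and that no other invariant law satisfies a certain analyticity condition. That condition was removed in \cite{DMZZ}.

The chain describes the effect of a random transposition on the cycles of a permutation. It therefore suggests that $PD(1)$ should appear whenever transpositions create long cycles, even if the permutation is far from uniform. Schramm \cite{Sch} confirmed this on the complete graph, at every time beyond the critical one. We prove the corresponding statement on the lattice.

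Fix $d\ge3$, and let $V=(\Z/L\Z)^d$ and $N=L^d$. Each nearest neighbor edge rings at the times of an independent Poisson process of rate one, and the particles at its ends are then exchanged. The position at time $\beta$ of the particle that started at $x$ is $\pi_\beta(x)$. This is the \emph{interchange process}. We write $\mathbf p_L(\beta)$ for the nonincreasing sequence of the cycle lengths of $\pi_\beta$ divided by $N$. Sequences carry the product topology. Let $\PP_\infty$ be the law of the same process on $\Z^d$, and set
\begin{align*}
\rho(\beta)&=\PP_\infty[\text{$0$ lies on an infinite cycle of }\pi_\beta],\\
\alpha(\beta)&=\PP_\infty[\text{$0$ and $e_1$ lie on two distinct infinite cycles of }\pi_\beta].
\end{align*}
We call $\beta$ \emph{supercritical} if $\rho(\beta)>0$.

T\'oth \cite{Toth} conjectured that all large $\beta$ are supercritical. This was proved by Elboim and Sly \cite{ES} for $d\ge5$ and by Klippel \cite{Kl} for $d\ge3$. Goldschmidt, Ueltschi and Windridge \cite{GUW} predicted the Poisson-Dirichlet law in the whole supercritical phase; see \cite[Conjecture 2]{IT} for the formulation on the torus. Klippel \cite{Kl}, adapting methods of \cite{OAI}, proved it for sufficiently large $\beta$. Our main result covers every $\beta$.

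\begin{theorem}{\bf (Poisson-Dirichlet law)}\label{main}
Let $d\ge3$ and $\beta>0$, and let $L\to\infty$.\\
(a) If $\rho(\beta)>0$, then $\mathbf p_L(\beta)/\rho(\beta)$ converges in law to $PD(1)$.\\
(b) If $k_L\to\infty$ and $k_L/N\to0$, then the fraction of sites on cycles longer than $k_L$ converges in probability to $\rho(\beta)$.
\end{theorem}

Thus infinite cycles on $\Z^d$ and macroscopic cycles on the torus occur at the same times and with the same density. The chain itself also appears in the limit.

\begin{theorem}{\bf (Split-merge dynamics)}\label{dyn}
Let $d\ge 3$ and $\rho(\beta)>0$. Then $\alpha(\beta)>0$, and
\[\Bigl(\rho(\beta)^{-1}\,\mathbf p_L\bigl(\beta+u/(dN)\bigr)\Bigr)_{u\ge0}\]
converges in law, in the Skorokhod topology, to the split-merge chain started from $PD(1)$ and jumping at rate $\alpha(\beta)$.
\end{theorem}

Ioffe and T\'oth \cite{IT} proved this for the stationary process, which corresponds to $\beta=\infty$, and conjectured it for supercritical $\beta$ with rate one \cite[Conjecture 3]{IT}. Since $\alpha\le\rho<1$, the conjecture holds after a time change, which cannot be omitted.

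The proofs in \cite{ES,Kl} compare an orbit with a random walk, using that finite cycles are rare. Here $\rho$ may be arbitrarily small, and no monotonicity in $\beta$ is available. Our large parameter is instead the number of infinite cycles that meet a large cube. The orbits leaving such a cube obey a law of large numbers, and a long orbit entering it has the same future, in law, as a random one of them. This makes the increments of a long orbit nearly independent, with errors that do not build up from scale to scale.

Section \ref{sec-pre} contains a concentration inequality and the proof that there are infinitely many infinite cycles. Section \ref{sec-mem} establishes the loss of memory just described. In Section \ref{sec-equi} we show that long orbits spread over the torus before they close. The theorems are proved in Section \ref{sec-PD}, and Section \ref{sec-rem} lists some open problems.

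\section{Preliminaries}\label{sec-pre}

We write $\pi=\pi_\beta$ and $X_k=\pi^k(0)$. The length of the cycle of $x$ is $\ell(x)$, and $\ell=\ell(0)$. Finite subsets of $\Z^d$ are regarded as subsets of $V$ for large $L$. Unless stated otherwise, limits are taken as $L\to\infty$, possibly along a subsequence.

The law of $\pi$ is invariant under the lattice symmetries and under time reversal, which maps $\pi$ to $\pi^{-1}$. As $\pi$ is a bijection, the configuration seen from $X_k$ has the same law as that seen from $0$. Finitely many steps of an orbit are determined, up to an event of small probability, by the rings within a bounded distance. Their law therefore converges to their law on $\Z^d$. This proves Theorem \ref{main}(b) when $\rho(\beta)=0$, so \emph{we assume from now on that $\rho=\rho(\beta)>0$}.

Fix $t_L\to\infty$ with $t_L\le L$ and $\PP[\ell>t_L]\to\rho$. A site $y$ is \emph{long} if $\ell(y)>t_L$. Let $\hP_y$ be the law conditioned on this event, and let $\hP=\hP_0$. Under $\hP$ the sequence $(X_k)_{k\in\Z}$ has stationary increments.

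A sequence $T\to\infty$ is \emph{safe} if $\ell/T\to\infty$ in $\hP$-probability. A sequence $h\to0$ is safe if $1/h$ is, or equivalently if $\hE(1-h)^\ell\to0$. By a diagonal argument, every safe $T$ is $o(T')$ for some safe $T'$.

Let $B$ be a cube and $0<s<\beta$. The \emph{early rings at $B$} are the rings during $[0,s]$ of edges with at least one end in $B$. Let $\pi^B$ be the permutation obtained when they are erased. Let $I_B$ be the event that all early rings at $B$ are on edges inside $B$. On $I_B$ they produce a permutation $\si_B$ of $B$, and $\pi=\pi^B\si_B$. The early rings are independent of all other rings, and
\[\mu(\si):=\PP[I_B,\ \si_B=\si]>0\ \text{ for every }\si,\qquad \PP[\pi\ne\pi^B]\le 2d|B|s.\]
Hence, on $V$ or on $\Z^d$, for every permutation $\si$ of $B$ and every event $\mathcal A$,
\begin{equation}\label{fe}
\PP[\pi\si\in\mathcal A]\le 2d|B|s+\PP[\pi\in\mathcal A]/\mu(\si).
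\end{equation}
If the orbit of $a$ first reaches $b\ne a$ at step $k$, then $b$ lies on a cycle of length $k$ of $\pi\circ(a\,b)$. So \eqref{fe} shows that for safe $T$ and fixed $a,b$, equal or not,
\begin{equation}\label{noreturn}
\lim_{t\to\infty}\limsup_{L\to\infty}\PP\bigl[t<\min\{k\ge1:\pi^ka=b\}\le2T\bigr]=0.
\end{equation}

The next lemma is a close relative of the negative correlation inequality of Klippel \cite[Lemma 2.1]{Kl}, which is also proved by relative entropy and is modeled on \cite{OAI}. We need a form with conditioning on the right side. As usual, $\Ent\Phi=\E\Phi\log\Phi-\E\Phi\log\E\Phi$.

\begin{lemma}\label{tens}
Let $\pi=t_n^{\xi_n}\cdots t_1^{\xi_1}$, where the $t_v$ are transpositions of a finite set and the $\xi_v\in\{0,1\}$ are independent. Let $A\subset D$ be sets of sites. For $a\in A$ let $z_a$ be the first site of $D$ among $\pi a,\pi^2a,\dots$. Then every positive symmetric function $\Phi$ of $(z_a)_{a\in A}$ satisfies
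\[\Ent\Phi\le\sum_{a\in A}\E\Ent(\Phi\mid z_b,\ b\ne a).\]
For any real symmetric $\Phi$, the same holds with $\Var$ in place of $\Ent$.
\end{lemma}

\begin{proof}
View the factors as gates on a cylinder. Gate $v$ has two incoming and two outgoing wires, and $\xi_v$ decides how they are matched. The \emph{strand} of $a$ is the path along the wires from $a$ to $z_a$. The strands together use no wire twice. Let $\Phi^{v,i}$ be the value of $\Phi$ when $\xi_v$ is set to $i$. For a $\si$-field $\mathcal H$, let $e_v(\mathcal H)$ be the entropy of the function $i\mapsto\E[\Phi^{v,i}\mid\mathcal H]$ under the law of $\xi_v$.

Follow the strands one after another, reading $\xi_v$ when $v$ is first met. Let $\mathcal H_v$ record this exploration up to the first arrival at $v$, or entirely if there is none. The chain rule for entropy gives
\[\Ent\Phi=\sum_v\E[e_v(\mathcal H_v);\ v\text{ is met}].\]
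Let $\mathcal G_v\supset\mathcal H_v$ record all the strands, each stopped at its first arrival at $v$. Entropy is a convex functional, so replacing $\mathcal H_v$ by $\mathcal G_v$ can only increase the sum. If two strands arrive at $v$, they use both incoming wires, and changing $\xi_v$ just exchanges their endpoints. In that case $e_v(\mathcal G_v)=0$. Thus
\[\Ent\Phi\le\sum_{a\in A}\sum_v\E[e_v(\mathcal G_v);\ \text{the strand of $a$, and no other, meets }v].\]
Now explore the strand of $a$ last. The gates read in this last stage are those met by no other strand, and the information available when such a gate $v$ is read is exactly $\mathcal G_v$. By the chain rule again, the inner sum is the expected entropy of $\Phi$ given the other strands. Conditioning only on their endpoints increases it.

For the variance, apply the result to $1+\eps\Phi$ and let $\eps\to0$.
\end{proof}

By discretizing time, the lemma applies to the interchange process, also when the rings of some edges are prescribed. It applies on $\Z^d$ with $D=A$ finite and $z_a=\infty$ for an orbit that never returns. To see this, add to $D$ all sites of the torus outside a large cube, identify them with $\infty$, and pass to the limit.

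A \emph{pin set} is a random $P\subset V$, independent of $\pi$, which contains the sites $x$ independently with probabilities $w(x)\in[0,1]$. Let $\pi_P(x)$ be the first pin among $x,\pi x,\pi^2x,\dots$, if there is one. For $A\subset V$ let $\pi_P(A)$ be the \emph{set} of pins reached in this way from $A$, and put
\[Z_g(A)=\sum_{p\in\pi_P(A)}g(p).\]

\begin{coro}\label{conc}
If $g$ is complex and $|g|\le1$, then $\Var Z_g(A)\le\E Z_1(A)$. If $0\le g\le1$, then for all real $\lambda$,
\begin{equation}\label{chern}
\E e^{\lambda Z_g(A)}\le\exp\bigl((e^\lambda-1)\E Z_g(A)\bigr).
\end{equation}
\end{coro}

\begin{proof}
Add a copy $x'$ of each site $x$. Before $\pi$, apply the transpositions $(x\,x')$ independently with probabilities $w(x)$. Let $D$ consist of $A$ and all the copies. Then $Z=Z_g(A)=\sum_a g'(z_a)$, where $g'(x')=g(x)$ and $g'=0$ on $A$. The variance bound follows from Lemma \ref{tens}.

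For \eqref{chern} we use the standard argument for self-bounding functions \cite[Chapter 6]{BLM}. One has $\Ent Y\le\E[Y\log(Y/c)-Y+c]$ for any constant $c>0$. Use this in Lemma \ref{tens} with $Y=e^{\lambda Z}$ and $c=e^{\lambda(Z-g'(z_a))}$. By convexity of $x\mapsto e^{-\lambda x}-1+\lambda x$,
\[\Ent e^{\lambda Z}\le(e^{-\lambda}-1+\lambda)\,\E Ze^{\lambda Z}.\]
This says that $(e^\lambda-1)^{-1}\log\E e^{\lambda Z}$ is nonincreasing in $\lambda$. Its limit at $0$ is $\E Z$.
\end{proof}

For finite $B\subset\Z^d$ let $K_B$ be the number of infinite cycles meeting $B$, and let $m(B)=\E_\infty K_B$. Since $K_B$ counts the sites of $B$ whose orbits never return to $B$, Lemma \ref{tens} gives $\Var K_B\le m(B)$.

\begin{lemma}\label{many}
$m(B)\to\infty$ as $B\uparrow\Z^d$.
\end{lemma}

\begin{proof}
The number $K\ge1$ of infinite cycles is constant, by ergodicity. Suppose that it is finite. Choose a set $A_1$ of $K$ sites for which the event $E_1$ that they lie on distinct infinite cycles has positive probability. Given $\eps>0$, choose a cube $C_1\supset A_1$ and an event $G_1$, determined by the rings inside $C_1$, with $\PP_\infty[E_1\mid G_1]>1-\eps$. Let $A_2,C_2,E_2,G_2$ be the translates by a far vector $z$. By mixing, $\PP_\infty[E_1\cap E_2\mid G_1\cap G_2]>1-3\eps$.

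Repeat the rings with period $\beta$, so that each cycle becomes a trajectory in continuous time. The following two events have probability tending to $0$ as $z\to\infty$.
\begin{itemize}
\item[(i)] A trajectory goes from one of the two cubes to the other and back. Indeed, a cube has finitely many outgoing excursions, and those that return are bounded.
\item[(ii)] $E_1\cap E_2$ occurs, one infinite cycle visits $A_1$ before $A_2$, and another visits $A_2$ before $A_1$. Indeed, a transposition within $A_1$ then creates an orbit going from $A_2$ to $A_1$ and back, and \eqref{fe} applies.
\end{itemize}
Let $E$ be the part of $E_1\cap E_2$ on which neither occurs. For large $z$ we can fix the rings inside $C_1$ and $C_2$ so that $E$ has conditional probability at least $1-4\eps$. We work under this conditional law.

Let $O_{12}$ be the event that some trajectory leaves $C_1$ and enters $C_2$ before re-entering $C_1$, and define $O_{21}$ likewise. These events do not depend on the fixed rings, so by time reversal they have equal probabilities. On $E$ exactly one of them occurs, and it gives the order in which all $K$ cycles visit $A_1$ and $A_2$. Hence each has probability $1/2+O(\eps)$.

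Apply Lemma \ref{tens} with $A=A_1\cup A_2$ and $\Phi=\#\{a:z_a\in A_2\}$. On $E$ we have $\Phi=K\one_{O_{12}}$, and any single $z_b$ determines this value. The lemma gives $K^2/4\le O(\eps K^3)$, which is false for small $\eps$.
\end{proof}

\section{Loss of memory along a cycle}\label{sec-mem}

We first show that rewiring an orbit near a typical one of its many sites has little effect on expectations. The idea of spreading one unit of variance or entropy over many steps is familiar from \cite{AKN,BDKY}.

Fix a cube $B\ni0$ and $s$ as above, and write $\pi^y=\pi^{y+B}$. Let $\gamma=(x_0,\dots,x_k)$ be a sequence of distinct sites, with end $y=x_k$. A permutation \emph{follows} $\gamma$ if it maps $x_i$ to $x_{i+1}$ for all $i<k$. Let $\PP[\gamma]$ be the probability that $\pi$ does so. Let $\si_\gamma$ be an independent uniform permutation of
\[A_\gamma=(y+B)\setminus\{x_0,\dots,x_{k-1}\},\]
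and for a function $G$ of a permutation put
\[\Delta_\gamma G=\E\bigl[G(\pi^y\si_\gamma)-G(\pi^y);\ \pi^y\text{ follows }\gamma\bigr].\]

\begin{lemma}\label{bessel}
There is $C=C(B,s)$ such that for every $x_0$, $G$ and $f$,
\[\Bigl|\sum_\gamma f(\gamma)\Delta_\gamma G\Bigr|^2\le C\,\E|G(\pi)|^2\sum_\gamma|f(\gamma)|^2\,\PP[\gamma],\]
where the sums run over all $\gamma$ starting at $x_0$.
\end{lemma}

\begin{proof}
With $\si=\si_{y+B}$, let
\[\chi_\gamma=\frac{\one_{I_{y+B}}}{\mu(\si)}\Bigl(\frac{\one\{\si\text{ is supported in }A_\gamma\}}{|A_\gamma|!}-\one\{\si=\mathrm{id}\}\Bigr),
\qquad R_\gamma=\chi_\gamma\one\{\pi\text{ follows }\gamma\}.\]
Where $\chi_\gamma\ne0$, $\pi$ follows $\gamma$ if and only if $\pi^y$ does. Hence $\Delta_\gamma G=\E[R_\gamma G(\pi)]$. Also, $R_\gamma$ has mean zero given all rings other than the early rings at $y+B$.

The product $R_\gamma R_{\gamma'}$ vanishes unless one sequence, say $\gamma$, extends the other, and then it equals $R_\gamma\chi_{\gamma'}$. This has mean zero if no edge touches both $y+B$ and $y'+B$. The sequences followed by a given $\pi$ have distinct ends, so each violates this condition with boundedly many others. As $\chi_\gamma$ is bounded,
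$\E|\sum f(\gamma)R_\gamma|^2\le C\sum|f(\gamma)|^2\PP[\gamma]$. Conclude by Cauchy-Schwarz.
\end{proof}

For a pin set $P$ and a function $g$, let $H(y)=Z_g(\{y\})$. This is $g(\pi_Py)$, or $0$ if the cycle of $y$ has no pin. Set
\[u(y)=\hE_yH(y),\qquad u^-(y)=\hE_y\bigl[H(y)\mid\pi^{-1}y,\dots,\pi^{-T}y\bigr].\]

\begin{prop}\label{memory}
Let $T$ be safe. Let $w$, a nonempty $Q\subset V$ and a complex $g$ with $|g|\le1$ depend on $L$ in such a way that
\[T\min_x w(x)\to\infty,\qquad \avg_{y\in Q}w(y+a)\to0\ \text{ for each }a\in\Z^d,\qquad\sum_xw(x)|g(x)|^2=o(|Q|).\]
Then
\begin{equation}\label{markov}
\avg_{y\in Q}\hE_y|u^-(y)-u(y)|\to0.
\end{equation}
Moreover, for each cube $B\ni0$, with $m=m(B)$,
\begin{equation}\label{box}
\avg_{y\in Q}|\E Z_1(y+B)-m|\to0,\qquad
\limsup\avg_{y\in Q}\Bigl|u(y)-\frac{\E Z_g(y+B)}m\Bigr|\le\frac2{\rho\sqrt m}.
\end{equation}
\end{prop}

\begin{proof}
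Let $y$ be uniform in $Q$, and write $Z_g=Z_g(y+B)$. With probability tending to one, no pin lies within a given bounded distance of $y$, while any of the orbits from $y+B$ that has $T$ distinct sites, forward or backward, meets a pin among them. By \eqref{noreturn}, $Z_1$ is then the number of sites of $y+B$ whose orbits do not return to $y+B$ within $t$ steps, up to an event whose probability vanishes as $L\to\infty$ and then $t\to\infty$. Thus $Z_1$ converges in law to $K_B$, and the first part of \eqref{box} holds. With $0/0=0$, Corollary \ref{conc} and the bound on $\Var K_B$ give
\begin{equation}\label{lln}
\avg_{y\in Q}\E\Bigl|\frac{Z_g}{Z_1}-\frac{\E Z_g}m\Bigr|\le\avg_{y\in Q}\frac{\E|Z_1-m|+\E|Z_g-\E Z_g|}m\le\frac2{\sqrt m}+o(1).
\end{equation}

Let $f_y$ be any functions of $\pi^{-1}y,\dots,\pi^{-T}y$ with $|f_y|\le1$. We claim that
\begin{equation}\label{swap}
\avg_{y\in Q}\hE_y\bigl[f_y\,(Z_g/Z_1-H(y))\bigr]\to0.
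\end{equation}
Condition on $P$. For $x\in V$ and $0\le j<2T$ let $G_{x,j}=\one\{\pi^jx\in P\}H(\pi^{j+1}x)$. Since passing to the next pin permutes $P$,
\[\sum_{x,j}|G_{x,j}|^2=2T\sum_{p\in P}|g(p)|^2.\]
Let $\gamma=(x_0,\dots,x_k)$ have end $y$. If $T\le k<2T$, $y\in Q$, and the last pin of $\gamma$ is $x_j$ with $j<k$, let $f_j(\gamma)=f_y(x_{k-1},\dots,x_{k-T})$. Otherwise let $f_j(\gamma)=0$. Summing over all starting points, $\sum_{j,\gamma}|f_j(\gamma)|^2\PP[\gamma]\le T|Q|$. Lemma \ref{bessel} and Cauchy-Schwarz yield
\begin{equation}\label{small}
\frac1{T|Q|}\Bigl|\sum_{j,\gamma}f_j(\gamma)\Delta_\gamma G_{x_0,j}\Bigr|\le C\Bigl(\frac1{|Q|}\sum_{p\in P}|g(p)|^2\Bigr)^{1/2}.
\end{equation}
The mean of the right side tends to $0$.

For given $y$ and $k$, at most one $\gamma$ is followed by $\pi^y$. So the normalized sum in \eqref{small} is an average over $y$ and $k$ of expectations of bounded functions of $\pi^y$. Replacing $\pi^y$ by $\pi$ changes it by $O(|B|s)$. Then $\gamma$ is the past of $y$, and it exists when $\ell(y)>k$. This event differs from $\{y\text{ is long}\}$ by probability $o(1)$.

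Outside a further event of probability $o(1)$, $\gamma$ has a pin, $y+B$ has none, and $\pi_P(A_\gamma)=\pi_P(y+B)$. The last statement holds because, by \eqref{noreturn}, the sites of $\gamma$ in $y+B$ reach $y$ after a tight number of steps, hence before any pin. Under $\pi\si_\gamma$ the orbit of $y$ cannot come back to $y$ without meeting a pin, since it must run through $\gamma$. By symmetry its first pin is uniform in $\pi_P(A_\gamma)$. Thus $G_{x_0,j}(\pi\si_\gamma)$ has conditional mean $Z_g/Z_1$, whereas $G_{x_0,j}(\pi)=H(y)$. As $s$ is arbitrary, \eqref{swap} follows.

Choose $f_y$ so that $f_y\cdot(u^-(y)-\E Z_g/m)=|u^-(y)-\E Z_g/m|$. Then \eqref{lln} and \eqref{swap} give
\[\limsup\avg_{y\in Q}\hE_y|u^-(y)-\E Z_g/m|\le2/(\rho\sqrt m).\]
This implies the second part of \eqref{box}. Together with Lemma \ref{many} it also implies \eqref{markov}.
\end{proof}

The next lemma says that a long cycle rarely avoids the pins if many orbits from a cube reach them. A related use of a uniform permutation of nearby sites appears in the proof of \cite[Theorem 1.3]{Kl}.

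\begin{lemma}\label{cap}
If $w\equiv h\to0$, then for every cube $B$,
\[\rho\limsup\hE(1-h)^\ell\le\limsup\frac1{\E Z_1(B)}.\]
\end{lemma}

\begin{proof}
We may assume that $0\in B$. Let $G$ be the indicator that the cycle of $0$ has no pin. Given $P$, apply Lemma \ref{bessel} with $x_0=0$ and $f=\one\{t\le k<2t\}$. By translation invariance we may again replace $\pi^y$ by $\pi$. With $\gamma=(X_0,\dots,X_k)$ we get
\[\E[(1-h)^\ell;\ \ell\ge2t]\le\avg_{t\le k<2t}\E[G(\pi\si_\gamma);\ \ell>k]+Ct^{-1/2}+O(|B|s).\]
With probability tending to one, $\gamma$ and $X_k+B$ have no pins. Then $Z=Z_1(X_k+B)$ of the excursions of $\pi$ from $A_\gamma$ contain a pin, and exactly one excursion ends at $X_k$. The cycle of $X_k$ under $\pi\si_\gamma$, which contains $0$, avoids the pins only if this last excursion has no pin and is taken before the other $Z$. This has conditional probability at most $1/(Z+1)$. Finally, by stationarity and \eqref{chern},
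\[\E\frac1{Z+1}=\int_0^1\E x^Z\,dx\le\frac1{\E Z_1(B)}.\]
Let $L\to\infty$, then $t\to\infty$, then $s\to0$.
\end{proof}

\section{Equidistribution of long orbits}\label{sec-equi}

Write $\ee(x)=\exp(2\pi\mathrm ix)$, and let $\|\cdot\|$ be the sup-distance to the integer lattice. Let $\tau_h$ be an independent variable with $\PP[\tau_h\ge k]=(1-h)^k$ for $k\ge0$. For $\xi\in(L^{-1}\Z/\Z)^d$ put
\[\ph_h(\xi)=\hE\,\ee(\xi\cdot X_{\tau_h}),\qquad\psi_h=\sqrt{1-\ph_h}.\]
By symmetry $\ph_h$ is real. The function $\psi_h$ is subadditive, being proportional to the $L^2$ norm of $1-\ee(\xi\cdot X_{\tau_h})$. Reflecting one coordinate, we obtain
\begin{equation}\label{refl}
\psi_h(2\xi_ie_1)\le2\psi_h(\xi)\qquad(1\le i\le d).
\end{equation}
The sequence $k\mapsto\hE\,\ee(\xi\cdot X_k)$ is positive definite. If $\Sigma$ is its spectral measure, then
\[1-\ph_h(\xi)=\Bigl(1-\frac h2\Bigr)\int\frac{4(1-h)\sin^2(\lambda/2)}{h^2+4(1-h)\sin^2(\lambda/2)}\,\Sigma(d\lambda).\]
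So $\ph_h\in[0,1]$, and $\ph_h$ is continuous and nondecreasing in $h$.

\begin{prop}\label{gap}
There is a safe $h$ such that $\ph_h(\xi)\le1/2$ for all $\xi\ne0$ and all large $L$.
\end{prop}

The proof uses the following counting lemma.

\begin{lemma}\label{count}
Let $\kappa\in L^{-1}\Z$ and $r>0$. Let $k_1<k_2<\dots$ be the times $k\ge1$ with $\|\kappa X_k\|\le r$. Let $F_k$ be a fixed nonnegative function of the configuration seen from $X_k$. Then $\hE\sum_{i\le n}F_{k_i}\le2^dn\,\hE F_0$.
\end{lemma}

\begin{proof}
By stationarity, it suffices to bound by $2^dn$ the number of times $-j<0$ for which time $0$ is among the first $n$ returns to the ball of radius $r$ around $\kappa X_{-j}$. For such times $\|\kappa X_{-j}\|\le r$. Cover this ball by $2^d$ cubes of side $r$. Each cube accounts for at most $n$ such times, because the later ones and time $0$ are all returns for the earliest.
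\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $h_L$ be the largest $h$ with $\max_{\xi\ne0}\ph_h(\xi)\le1/2$, or $0$ if there is none. If $\hE(1-h_L)^\ell\to0$, then $h=\min(h_L,t_L^{-1/2})$ has the required properties. Suppose instead that $\hE(1-h_L)^\ell$ stays above a positive constant along a subsequence. For small $\eta>0$ define $h_*$ and $T$ by
\[\hE(1-h_*)^\ell=\eta,\qquad T=\bigl\lceil h_*^{-1}\sqrt{\log(1/\eta)}\bigr\rceil.\]
Then $h_*>h_L$, and $h_*\to0$ as $L\to\infty$. We shall contradict Lemma \ref{cap}.

\medskip\noindent
1) \emph{Nearly independent increments.}
In this proof $o(1)$ denotes a quantity that tends to $0$ with $\eta$, uniformly in $L\ge1/\eta$, in $h\in[h_*,\eta]$ and in $\xi$, all other constants being fixed. Along any sequence of such parameters with $\eta\to0$, $T$ is safe and $Th_*\to\infty$. So Proposition \ref{memory} supplies errors of this kind.

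Apply it with $Q=V$, $w\equiv h$ and $g(x)=\ee(\xi\cdot x)$. Let $\mathcal F_T$ be generated by $X_{-1},\dots,X_{-T}$. Then
\begin{equation}\label{ind}
\hE\bigl|\hE[\ee(\xi\cdot X_{\tau_h})\mid\mathcal F_T]-\ph_h(\xi)\bigr|=o(1),
\end{equation}
and the same holds with $2T$ in place of $T$. Now $\tau_{h/J}$ is distributed as $\tau_h$ plus, with probability $1-1/J$, an independent copy of $1+\tau_{h/J}$. The added $1$ changes the law by at most $h$ in total variation. So \eqref{ind} gives $\ph_{h/J}=\ph_h/J+(1-1/J)\ph_h\ph_{h/J}+o(1)$ when $h/J\ge h_*$, that is,
\begin{equation}\label{res}
\ph_{h/J}=\frac{\ph_h}{1+(J-1)\psi_h^2}+o(1).
\end{equation}
In particular,
\begin{equation}\label{slow}
\ph_{h/J}(\xi)>1/2\quad\text{implies}\quad\psi_h(\xi)^2\le1/J+o(1).
\end{equation}

Translating $B$ by $e_i$ multiplies $\E Z_g(B)$ by $\ee(\xi_i)$. Hence \eqref{box} and Lemma \ref{many} give $\ph_h(\xi)\,|1-\ee(\xi_i)|=o(1)$. For small $\eta$, $\ph_\eta(\xi)>1/2$ therefore forces $\|\xi\|\le1/100$, and then $\|9\xi\|=9\|\xi\|$. By \eqref{slow} and subadditivity, $\ph_{h/243}(\xi)>1/2$ implies $\ph_h(9\xi)>1/2$. Since $9=243^{2/5}$, induction and monotonicity show that for $h\in[h_*,\eta]$,
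\begin{equation}\label{growth}
\ph_h(\xi)>1/2\quad\text{implies}\quad\|\xi\|\le\tfrac1{10}(h/\eta)^{2/5}.
\end{equation}

\medskip\noindent
2) \emph{Projection along a slow frequency.}
Since $h_*>h_L$, some $\xi\ne0$ has $\ph_{h_*}(\xi)>1/2$. Let $\kappa=2\|\xi\|$ and
\[Y_k=\kappa X_k\in(\R/\Z)^d.\]
By \eqref{refl} and \eqref{slow}, for each fixed $J$,
\begin{equation}\label{kappa}
\psi_h(\kappa e_1)^2\le4/J+o(1)\qquad\text{if }h\ge Jh_*.
\end{equation}
Let $D(h)$ be the least integer $j\ge1$ with $\ph_h(j\kappa e_1)\le1/2$, and let $r(h)=1/D(h)$. This is the distance that $Y$ travels in time $1/h$. By \eqref{growth}, $D(h)$ exists and
\begin{equation}\label{radius}
r(h)\ge\kappa\,(\eta/h)^{2/5}.
\end{equation}
Let $\zeta=\tau_{h_*}$ and $\nu(r)=\#\{1\le k\le\zeta:\|Y_k\|\le r\}$. Put $\eps=4^{-d}/24$. We claim that there is a constant $\Lambda$ such that, for small $\eta$,
\begin{equation}\label{claim}
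\hP\bigl[\nu(3r(h))\ge\Lambda/h\bigr]\le\eps\qquad\text{for all }h\in[h_*,\eta].
\end{equation}

We take $J_1$, $J$, $\Lambda$ and $1/\eta$ large, in this order. Constants $C$ below depend only on $d$. If $h\le\eps\Lambda h_*$, then \eqref{claim} follows from $\E\zeta\le1/h_*$. So let $h>\eps\Lambda h_*$, set
\[h_1=h/J,\qquad h_2=h_1/J_1,\qquad D=D(h),\qquad r=r(h),\qquad R=r(h_2),\]
and assume inductively that \eqref{claim} holds for $h_2$. Let $\tau$ be the sum of two independent copies of $\tau_{h_1}$.

\medskip\noindent
3) \emph{Displacement in time $\tau$.}
By \eqref{kappa} and the choice of $\Lambda$,
\[\psi_h(\kappa e_1)^2\le\psi_{h_2}(\kappa e_1)^2\le1/J.\]
In particular $D(h_2)\ge2$. For $j<D(h_2)$, \eqref{slow} gives $\psi_h(j\kappa e_1)^2\le2/(JJ_1)$. By subadditivity $D>24(D(h_2)-1)$, so $12r\le R$.

For the same $j$ we have $1-\ph_{h_1}(j\kappa e_1)\le1/J_1+o(1)$. The average of $\ee(jx)$ over $0\le j<D(h_2)$ has modulus at most $1/2$ when $\|x\|\ge R$. Applying this to each coordinate and to both summands of $\tau$, we get
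\begin{equation}\label{stay}
\hP[\|Y_\tau\|\ge2R]\le5d/J_1.
\end{equation}

Next we show that
\begin{equation}\label{spread}
\hE\sup_z\hP\bigl[\|Y_\tau-z\|\le12r\mid\mathcal F_T\bigr]\le CJ^{-3/2}.
\end{equation}
The indicator of $\|x\|\le r/2$ is at most $C\prod_i|D^{-1}\sum_{0\le j<D}\ee(jx_i)|^2$. Expand this product, and use \eqref{ind} twice and then \eqref{res}. The left side of \eqref{spread} is at most
\begin{equation}\label{esseen}
CD^{-d}\sum_{j\in\Z^d,\ |j|_\infty<D}\bigl(1+(J-1)\psi_h(\kappa j)^2\bigr)^{-2}+o(1).
\end{equation}
Let $v\ge J^{-1/2}$, and let $E$ be the set of integers $|j|\le2D$ with $\psi_h(j\kappa e_1)\le2v$. As $j$ goes from $0$ to $D$, $\psi_h(j\kappa e_1)$ goes from $0$ to at least $2^{-1/2}$ in steps of size at most $v$. For each integer $i\ge0$ with $6vi\le2^{-1/2}$, it thus takes a value in $[6vi,6vi+v]$ at some $j_i\in[0,D]$. By subadditivity the sets $j_i+E$ are disjoint, so $|E|\le CvD$. By \eqref{refl}, the fraction of the $j$ in \eqref{esseen} with $\psi_h(\kappa j)\le v$ is at most $\min(1,Cv)^d\le Cv^3$. Summing over dyadic $v$ proves \eqref{spread}.

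\medskip\noindent
4) \emph{Passing to the smaller ball.}
Let $n=\lfloor\Lambda/(2h)\rfloor$, $n_1=\lfloor\eps^2n\rfloor$ and $n_2=\lceil\Lambda/h_2\rceil$. We show that
\begin{equation}\label{two}
\hP[\nu(12r)\ge n_1]\le2\eps.
\end{equation}
By the induction hypothesis, $\nu(3R)<n_2$ and $\zeta\le T$ with probability at least $1-\eps-o(1)$. Suppose that this happens and that $\nu(12r)\ge n_1$. Each of the first $n_1$ times $k\ge1$ with $\|Y_k\|\le12r$ then has one of three types:
\begin{itemize}
\item[(a)] $k\le\tau$;
\item[(b)] $\|Y_k-Y_{k-\tau}\|\ge2R$;
\item[(c)] $k=j+\tau$, where $j\le T$ is one of the first $n_2$ positive times with $\|Y_j\|\le3R$.
\end{itemize}
The expected number of type (a) is at most $2J/h$. By Lemma \ref{count} and \eqref{stay}, the expected number of type (b) is at most $Cn_1/J_1$. For type (c), both $Y_j$ and the condition on $j$ are determined by the $T$ steps before time $j$. Condition on these steps, and use Lemma \ref{count} and \eqref{spread}. The expected number is at most $Cn_2J^{-3/2}$. By Markov's inequality,
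\[\hP[\nu(12r)\ge n_1]\le\eps+C\bigl(J/\Lambda+1/J_1+J_1J^{-1/2}\bigr)+o(1),\]
which gives \eqref{two}.

\medskip\noindent
5) \emph{Squaring the probability.}
Let $Q=\{x\in V:\|\kappa x\|\le6r\}$ and $Q_0=\{x\in V:\|\kappa x\|\le3r\}$. Covering the larger ball by cubes of side $3r$ shows that $|Q|\le4^d|Q_0|$. For $y\in Q$ let $f^\pm(y)=(1-h_*)^{k^\pm}$, where $k^+$ and $k^-$ are the times of the $n$th return to $Q$ of the forward and the backward orbit of $y$. Cut the orbit of $x\in Q_0$ at its $n$th return $y$ to $Q$. The map $x\mapsto y$ is injective, so
\begin{equation}\label{cut}
\hP[\nu(3r)\ge2n]\le4^d\avg_{y\in Q}\hE_y[f^-(y)f^+(y)].
\end{equation}
By \eqref{two} and time reversal, $\hE_yf^-(y)\le2\eps$. Up to an error $(1-h_*)^T=o(1)$, $f^-(y)$ is a function of the last $T$ steps before $y$.

Take $g=\one_Q$, with $w=h_*$ off $Q$ and $w=\max(h_*,1/n)\le1/(\eps n)$ on $Q$. Proposition \ref{memory} applies. If $k^+<\ell(y)$, then
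\[\E[H(y)\mid\pi]\ge(1-h_*)^{k^+}\bigl(1-(1-1/n)^n\bigr)\ge f^+(y)/2.\]
The case $k^+\ge\ell(y)$ contributes at most $\eta$ to $\hE_yf^+(y)$. Further, $H(y)=1$ requires either a pin at one of the first $n_1$ visits to $Q$, or no pin before the $n_1$th return. So $u(y)\le n_1/(\eps n)+2\eps\le3\eps$ by \eqref{two}. By \eqref{markov}, the right side of \eqref{cut} is at most
\[4^d\cdot2\cdot2\eps\cdot3\eps+o(1)\le\eps.\]
This proves \eqref{claim}.

\medskip\noindent
6) \emph{The contradiction.}
Now fix $\eta$ and $h\le\eta$, and let $L\to\infty$, so that eventually $h\ge h_*$. Let $B$ be a cube of side $\lfloor(\eta/h)^{2/5}\rfloor$, and take $w\equiv h_*$. By \eqref{radius} and \eqref{claim}, the orbit of a long site of $B$ reaches a pin after fewer than $\Lambda/h$ returns to $B$ with probability at least $1-\eps-\eta\ge1/2$. A given pin is reached in this way from at most $\Lambda/h+1$ sites. Hence
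\[\liminf\E Z_1(B)\ge\frac{\rho|B|}{2(\Lambda/h+1)}.\]
Since $2d/5>1$, the right side tends to infinity as $h\to0$. But Lemma \ref{cap} bounds the left side by $1/(\rho\eta)$.
\end{proof}

\section{The Poisson-Dirichlet law and its dynamics}\label{sec-PD}

\begin{proof}[Proof of Theorem \ref{main}]
Take $h$ from Proposition \ref{gap}. Choose a safe $\delta$ with $\delta/h\to0$ and a safe $T$ with $T\delta\to\infty$. Since $\ell\le N$, we have $\delta N\to\infty$.

Fix a small $\eps$ with $1/\eps$ an integer, and a cube $B\ni0$. Let $m=m(B)$. All estimates below hold when $B$ is large in terms of $\eps$, so that $m$ is large by Lemma \ref{many}, and $L$ is large in terms of $B$. Implied constants depend only on $d$ and $\rho$. A random variable $\Xi$ is called \emph{negligible} if $\E\min(1,|\Xi|)=O(\eps)$.

\medskip\noindent
1) \emph{Uniform permutations inside $\pi$.}
Choose $s<\beta$ with $2d|B|^2s\le1$, and let $c=\min(1/2,\ |B|!\min_\si\mu(\si))$. Independently of the rings, pick $\lfloor\delta N/c\rfloor$ translates of $B$, uniformly subject to the condition that no edge touches two of them. Given the others, each is uniform among $(1-o(1))N$ positions.

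Declare such a cube $v$ a \emph{mixer} with probability $c/(|B|!\,\mu(\si_v))$ if $I_v$ occurs, and never otherwise. The cubes are then mixers independently with probability $c$. We may assume that the number $M$ of mixers is $(1+o(1))\delta N$. Given the cubes and the set of mixers,
\[\pi=\tilde\pi\prod_{v\text{ a mixer}}\si_v,\]
where the $\si_v$ are independent and uniform, and $\tilde\pi$ is independent of them. Here $\tilde\pi$ is obtained by erasing the early rings at the mixers. Relative to the law of the interchange process, its conditional law has density at most
\begin{equation}\label{density}
2^M(1-c)^{-\delta N/c}\le e^{3M}.
\end{equation}

Choose $t$ so that on $\Z^d$ the expected number of sites of $B$ that do not return to $B$ within $t$ steps is at most $m+1$. Follow the $\tilde\pi$-orbit of each site of a mixer until it is next in a mixer. Discard this path if it returns to the same mixer within $t$ steps, and call it a \emph{link} otherwise. A mixer $v$ has the same number $d_v$ of incoming and outgoing links. By local convergence and the choice of $s$,
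\begin{equation}\label{degree}
\E d_v\le m+3
\end{equation}
for a uniformly chosen mixer. The permutation $\si_v$ induces a uniform matching of the incoming with the outgoing links, and the resulting circuits belong to distinct cycles of $\pi$.

Let $W'$ be a uniform set of $M'=\lfloor\eps^2M\rfloor$ mixers. Let $W$ be the set of the other mixers and $P_W$ their union. Let $W''$ be an independent uniform sample of $M''=\lfloor m^{1/3}M\rfloor$ sites. Given $W$, we use the pin set $P=P_W\cup P_0$, where $P_0$ has constant density $\delta m^{2/3}$.

\medskip\noindent
2) \emph{The mean destination of an orbit.}
In this step $W$ is fixed, and expectations refer to an interchange process independent of $W$. For $g:V\to[0,1]$, Proposition \ref{memory} applies with $Q=V$. Put $\bar g=\avg_yu(y)$ and $F=u-\bar g$. Let $\mathcal K$ be convolution with the law of $X_{\tau_h}$ under $\hP$, and let $\langle\cdot,\cdot\rangle$ be the normalized inner product on $V$.

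The mean density of pins is $o(h)$. So for a uniform $x$, $H(x)=H(\pi^{\tau_h}x)$ with probability tending to one. By \eqref{markov},
\[\langle F,F\rangle=\langle F,u\rangle=\avg_y\hE_y[F(\pi^{-\tau_h}y)H(y)]+o(1)=\langle\mathcal KF,F\rangle+o(1).\]
Proposition \ref{gap} gives $\langle\mathcal KF,F\rangle\le\frac12\langle F,F\rangle$, so $\langle F,F\rangle\to0$. A uniform site is unlikely to reach a pin unless it is long. Using also \eqref{box}, we obtain, uniformly in $W$ and $g$,
\begin{equation}\label{means}
\avg_y|\E Z_g(\{y\})-\rho\bar g|\to0,\qquad\avg_y|\E Z_g(y+B)-m\bar g|\le3\sqrt m/\rho.
\end{equation}

\medskip\noindent
3) \emph{The actual destinations.}
Let $\mathcal N$ be the set of functions with values in $\{0,\eps,2\eps,\dots,1\}$ that are constant on each cube of $W$ and on $V\setminus P_W$. Then $|\mathcal N|\le(2/\eps)^{M+1}$. We claim that with probability $1-O(\eps)$, the permutation $\tilde\pi$ satisfies, for all $g\in\mathcal N$ and all $U\subset W'$,
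\begin{equation}\label{quasi}
Z_g\bigl(\textstyle\bigcup U\bigr)=m|U|\bar g+O(\eps mM'),\qquad Z_g(W'')=\rho M''\bar g+O(\eps M'').
\end{equation}

We first prove this for an interchange process independent of $W,W',W''$. Fix $W$ and $g$. By \eqref{means}, each successive $v\in W'$ has $|\E Z_g(v)-m\bar g|>\eps m$ with conditional probability at most $C/(\eps\sqrt m)$. The chance that this happens $\eps M'$ times is at most $2^{M'}(C/(\eps\sqrt m))^{\eps M'}$, which is $o(1/|\mathcal N|)$ for large $m$. Also, $\sum_{v\in W'}|\E Z_1(v)-m|=o(M)$ in probability, by \eqref{box}. So for most choices of the cubes,
\[\sum_{v\in W'}|\E Z_g(v)-m\bar g|=O(\eps mM')\qquad\text{for all }g\in\mathcal N.\]
In the same way, $\sum_{y\in W''}|\E Z_g(\{y\})-\rho\bar g|=O(\eps M'')$.

The difference $\sum_{v\in U}Z_g(v)-Z_g(\bigcup U)$ lies between $0$ and the number of links joining two different members of $W'$. The bound \eqref{degree} holds for the independent process too, and $W'$ is a random subset. So this number has mean at most $2\eps^2mM'$. For $W''$ the corresponding difference is at most the number of sample points whose orbit meets another sample point no later than its first pin. This number has mean at most $2m^{-1/3}M''$, because of $P_0$. By Markov's inequality, with probability $1-O(\eps)$ the sets $W,W',W''$ are such that \eqref{quasi} holds with the left sides replaced by their expectations.

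Fix such sets. By \eqref{chern}, each relation in \eqref{quasi} fails with probability at most $2\exp(-\eps^2\min(mM',M'')/C)$. For large $m$ this tends to zero even after multiplication by $2^M|\mathcal N|e^{3M}$. In view of \eqref{density}, the claim follows for $\tilde\pi$.

\medskip\noindent
4) \emph{Restatement in terms of links.}
For $g=\one_{V\setminus P_W}$ we have $Z_g(\bigcup W')\le|P_0|$, so $\bar g$ is negligible by \eqref{quasi}. For $g\equiv1$ we have $\bar g\to1$. Hence $1-\bar g$ is negligible for $g=\one_{P_W}$.

Call a link leaving $W'$ \emph{spoiled} if it ends in $W'$ or meets $P_0$ before its end. The number of unspoiled links is $Z_g(\bigcup W')$ with $g=\one_{P_W}$. By \eqref{degree} and \eqref{quasi}, the expected number of spoiled links is $O(\eps mM')$.

Let $F_U$ be the set of links leaving $U$, and let $e^+$ be the mixer at which a link $e$ ends. For $g\in\mathcal N$ vanishing off $P_W$, the sum $\sum_{e\in F_U}g(e^+)$ differs from $Z_g(\bigcup U)$ by at most the number of spoiled links.

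Let $F''$ be the set of links that end in $W$ and have in their interior a sample point whose first pin is the end of the link. For the same $g$, the sum $\sum_{e\in F''}g(e^+)$ differs from $Z_g(W'')$ by at most the number of sample points lying in a mixer, on a discarded path, or on a link that ends in $W'$. This number has mean $O(\eps^2M'')$. In particular, $|F''|/M''-\rho$ is negligible.

Select one such sample point on each link of $F''$. Its $\pi$-cycle meets a mixer. For every fixed $t'$, a uniform site has this property without being long with probability at most $\PP[t'<\ell\le t_L]+O(t'|B|\delta)$. So all but $o(M'')$ of the selected points are long. The expected number of long sample points is $(\rho+o(1))M''$. Therefore the selected points and the long sample points coincide up to a negligible fraction of $M''$.

\medskip\noindent
5) \emph{Every union of cycles is evenly spread.}
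Condition on everything except the $\si_v$. Let $S$ be a set of links with $k_v$ incoming and $k_v$ outgoing links at each $v$. Put $\theta_v=k_v/d_v$, or $\theta_v=1$ if $d_v=0$. The probability that $S$ is a union of circuits is
\[\prod_v\binom{d_v}{k_v}^{-1}\le\prod_v(d_v+1)\,\theta_v^{k_v}(1-\theta_v)^{d_v-k_v}=\mathbb Q_\theta[\{S\}]\prod_v(d_v+1).\]
Here $\mathbb Q_\theta$ selects each link $e$ independently with probability $\theta_{e^+}$. For a fixed set $F$ of links, Hoeffding's inequality shows that
\begin{equation}\label{hoeff}
\Bigl||S\cap F|-\sum_{e\in F}\theta_{e^+}\Bigr|\le\sqrt{|F|M}\,\log m
\end{equation}
fails with $\mathbb Q_\theta$-probability at most $2\exp(-2M\log^2m)$.

There are $\prod_v(d_v+1)$ possible $\theta$. By \eqref{degree}, this product is at most $(m^2+1)^M$ with probability $1-O(1/m)$. A union bound now shows that, with probability $1-O(\eps)$, \eqref{hoeff} holds for \emph{every} union of circuits $S$, for all the sets $F_U$ and for $F''$. Its right side is a negligible fraction of $mM'$ and of $M''$, respectively.

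Given a union $S$ of cycles of $\pi$, apply this to its links. Round $(\theta_v)_{v\in W}$ to a function $g\in\mathcal N$ that vanishes off $P_W$. We have $|S\cap F_U|=\sum_{v\in U}k_v$. Combine \eqref{quasi}, step 4 and \eqref{hoeff}, taking for $U$ the set where $k_v>m\bar g$ and its complement in $W'$. It follows that
\begin{equation}\label{even}
\avg_{v\in W'}\Bigl|\frac{k_v}m-\bar g\Bigr|+\Bigl|\frac{\#\{\text{long sample points in }S\}}{\rho M''}-\bar g\Bigr|
\end{equation}
is bounded, for all $S$ at once, by a negligible variable. From now on let $v$ be a uniform member of $W'$. The choice $S=V$ shows that $d_v/m-1$ is negligible.

\medskip\noindent
6) \emph{Conclusion.}
For a cycle $\mathcal C$ of $\pi$ let $x_{\mathcal C}=|\mathcal C|/(\rho N)$. Let $q_{\mathcal C}$ be the fraction of the links entering $v$ that belong to $\mathcal C$, or $0$ if $d_v=0$. Form $S$ by keeping each cycle independently with probability $1/2$. The sample $W''$ is independent of $\pi$ and $S$, and $M''\to\infty$. So \eqref{even} shows that the bounded variable
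\[\sum_{\mathcal C\subset S}\bigl(x_{\mathcal C}\one\{|\mathcal C|>t_L\}-q_{\mathcal C}\bigr)\]
is negligible. Take its variance over the choice of $S$. Since $t_L=o(N)$, we get
\begin{equation}\label{l2}
\E\sum_{\mathcal C}(x_{\mathcal C}-q_{\mathcal C})^2=O(\eps).
\end{equation}
Given everything except $\si_v$, the nonzero $q_{\mathcal C}$ are the normalized cycle lengths of a uniform permutation of $d_v$ objects. Moreover $d_v\ge m/2$ with probability $1-O(\eps)$. Ranking does not increase $\ell_2$ distances, so \eqref{l2} proves (a).

For (b), the parts of $PD(1)$ sum to one, so by (a) the fraction in question is at least $\rho-o(1)$ in probability. Its mean is at most $\rho+o(1)$ by local convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}]
By Lemma \ref{many}, a large cube containing $0$ and $e_1$ meets two infinite cycles with positive probability. Some permutation of the cube then routes one incoming half-orbit through $0$ and another through $e_1$, and sends both on to infinity. So $\alpha(\beta)>0$ by \eqref{fe}.

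We keep the notation of the last proof, and condition on everything except $\si_v$. Continue each of the $d_v$ links leaving $v$ until it returns to $v$. Call the resulting paths \emph{arcs}, and write their lengths as $\rho Ny_j$. The permutation $\si_v$ joins the arcs according to a uniform permutation $\Pi$ of $d_v$ objects. Such arcs are also used in the proof of \cite[Theorem 1.4]{Kl}.

Two objects share a cycle of a uniform permutation with probability $1/2$. Consider the normalized cycle lengths of such a permutation, and its cycle lengths weighted by the $y_j$. Their expected squared $\ell_2$ distance is
\begin{equation}\label{arcs}
\tfrac12\sum_j(y_j-1/d_v)^2+\tfrac12\Bigl(\sum_jy_j-1\Bigr)^2.
\end{equation}
By \eqref{l2}, this has mean $O(\eps)$. Thus the arcs are short, and they cover almost all long sites.

On the time scale $u$, the rings after time $\beta$ form a Poisson process of rate one, on independent uniform edges $\{a_i,b_i\}$. It suffices to find the joint limit law of the partitions after the first $k$ rings, for fixed $k$. We let $L\to\infty$, then $B\uparrow\Z^d$, then $\eps\to0$ and an auxiliary integer $t'\to\infty$.

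Call ring $i$ \emph{effective} if the $\pi$-orbits of $a_i$ and $b_i$ do not return to $\{a_i,b_i\}$ within $t'$ steps. In the limit these events are independent, and each has probability $\alpha(\beta)$. With high probability the pieces of orbit involved avoid $v$ and the other rings. In that case the effective rings are determined without $\si_v$, and an ineffective ring only attaches or detaches a piece of length at most $t'$.

With high probability the ends of the effective rings lie on distinct arcs. They lie on arcs because their cycles are longer than $t'$. Ends of two different rings share an arc with probability $O(\E\sum y_j^2)$. If $a_i$ and $b_i$ share an arc, then multiplication by $(a_i\,b_i)$ puts one of them on a cycle of length between $t'$ and $N\max_jy_j$. This is unlikely by \eqref{fe} and Theorem \ref{main}(b).

Up to vanishing errors, the successive partitions are therefore the $y$-weighted cycle lengths of $\Pi$ multiplied by disjoint transpositions, one for each effective ring. Each such product is a uniform permutation, so by \eqref{arcs} the weights may be replaced by $1/d_v$. By conjugation invariance, the transpositions may be taken uniformly at random, subject to being disjoint. As $d_v\to\infty$ this constraint disappears. Each transposition then merges or uniformly splits size-biased parts, so the partitions converge to the split-merge chain started from $PD(1)$.
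\end{proof}

\section{Concluding remarks}\label{sec-rem}

\noindent
1) We have not shown that $\rho$ is nondecreasing, or that the supercritical times form a half-line, as predicted in \cite[Conjecture 1]{IT}. Theorem \ref{main} shows that the macroscopic mass in that conjecture exists and equals $\rho$. The question on the torus is thus the same as the one on $\Z^d$.

\medskip\noindent
2) The assumption $d\ge3$ enters only in steps 3 and 6 of the proof of Proposition \ref{gap}. The proof gives no rate of convergence. One expects $\PP_\infty[\ell=k]$ to be of order $k^{-d/2}$ at every supercritical time.

\medskip\noindent
3) If permutations are weighted by $\theta^{\#\text{cycles}}$, the predicted limit \cite{GUW} is $PD(\theta)$, the reversing law found in \cite{MZZ} for unequal splitting and merging probabilities. Lemmas \ref{tens} and \ref{bessel} use the independence of the rings, and our argument does not cover $\theta\ne1$.

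\end{document}
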